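\documentclass[12pt,reqno]{amsart}
\usepackage[textheight=22cm,textwidth=16.6cm,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Regularity of stable solutions to $k$-Hessian equations]{Regularity of stable solutions to $k$-Hessian equations up to the optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $S_k(D^2u)=\lambda f(-u)$ in a domain of $\R^n$, where $S_k$ is the $k$-Hessian operator. It has singular stable solutions when $n\geq 2k+8$. Below this dimension, the regularity of stable solutions was known under radial symmetry.

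We prove, for every $k\geq2$ and without symmetry, that the extremal solution of the Dirichlet problem in a uniformly convex domain is smooth in the optimal range $n\leq 2k+7$. We assume that $f^{1/k}$ is positive, increasing, convex, and superlinear. For six pairs $(k,n)$, all with $k\leq6$, we also need $f^{1/7}$ to be convex. In the same range we obtain a H\"older estimate whose constants do not depend on $f$, and in every dimension we obtain energy and $W^{2,2+\gamma}$ bounds.
\end{abstract}

\maketitle

\section{Introduction}

Let $2\leq k\leq n$, and let $S_k(D^2u)$ be the $k$-th elementary symmetric function $\sigma_k$ of the eigenvalues of $D^2u$. For a positive function $f$, a parameter $\lambda>0$, and a smooth bounded domain $\Omega\subset\R^n$, we study the Hessian equation
\begin{equation}\label{eq}
S_k(D^2u)=f(-u)\qquad\text{in }\Omega
\end{equation}
and the Gelfand-type problem
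\begin{equation}\label{Dir}
\left\{\begin{array}{rcll}
S_k(D^2u)&=&\lambda f(-u)&\quad\text{in }\Omega,\\
u&=&0&\quad\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
Solutions are always assumed to be \emph{admissible}: the eigenvalues of $D^2u$ lie in the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. In particular they are subharmonic, and solutions of \eqref{Dir} are negative in $\Omega$. For admissible $u$, the matrix $T=(\partial S_k/\partial u_{ij})$ is positive definite and divergence free. We write
\[
L\xi=T^{ij}\xi_{ij}=\diver(T\nabla\xi)\qquad\text{and}\qquad |\nabla\xi|_T^2=T\nabla\xi\cdot\nabla\xi.
\]

Equation \eqref{eq} is the Euler--Lagrange equation of
\[
\int_\Omega\Big(\frac{-u\,S_k(D^2u)}{k+1}-F(-u)\Big)dx,\qquad F'=f.
\]
A solution is called \emph{stable} when the second variation is nonnegative, that is, when
\begin{equation}\label{stab}
\int_\Omega f'(-u)\,\xi^2\,dx\leq\int_\Omega|\nabla\xi|_T^2\,dx\qquad\text{for all }\xi\in C^1_c(\Omega).
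\end{equation}
For problem \eqref{Dir} one replaces $f$ by $\lambda f$.

When $k=1$ the operator is the Laplacian, and the regularity of stable solutions has a long history; see the survey \cite{C2}. Crandall and Rabinowitz \cite{CR} treated exponential and power-like nonlinearities. Brezis and V\'azquez \cite{BV,B} asked whether, for a general convex nonlinearity, the extremal solution has finite energy in all dimensions and is bounded in low dimensions. After partial results, among them those of Nedev \cite{N} and Cabr\'e \cite{C}, both questions were answered by Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS}, who reached the optimal range $n\leq9$.

For $k\geq2$, bifurcation for problems such as \eqref{Dir} was studied by Jacobsen \cite{J}. The expected counterpart of the range $n\leq9$ is
\begin{equation}\label{dim}
n\leq 2k+7.
\end{equation}
Indeed, for $n>2k$ the function $u=2k\log|x|$ solves \eqref{Dir} in $B_1\setminus\{0\}$ with $f(t)=e^t$ and a suitable $\lambda$. By Hardy's inequality with weight $|x|^{2-2k}$, it satisfies the stability inequality exactly when $2(n-2k)\leq(n-2k)^2/4$, that is, when $n\geq2k+8$. Jacobsen and Schmitt \cite{JS} described all radial solutions for this nonlinearity, and S\'anchez and Vergara \cite{SV} studied radial solutions for power nonlinearities. Navarro and S\'anchez \cite{NS} proved that radial stable solutions are bounded in the range \eqref{dim} for general nonlinearities. These last three works rely on the reduction to an ordinary differential equation. We know of no earlier result that reaches \eqref{dim} for nonradial solutions.

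In this paper we answer the Hessian versions of the two questions of Brezis and V\'azquez in uniformly convex domains. Since $S_k$ is homogeneous of degree $k$, the natural convexity hypothesis is that $f^{1/k}$ be convex. It suffices for the energy bound in all dimensions. It also suffices for regularity in the whole range \eqref{dim}, except for the six pairs $(k,n)$ in
\[
\mathcal E=\{(2,10),\ (2,11),\ (3,13),\ (4,15),\ (5,17),\ (6,19)\},
\]
where we need a stronger hypothesis. Precisely, our assumption is that
\begin{equation}\label{conv}
f^{1/p}\ \text{ is convex, where }\quad
p=\begin{cases}k&\text{if }(k,n)\notin\mathcal E,\\ 7&\text{if }(k,n)\in\mathcal E.\end{cases}
\end{equation}
Equivalently, $ff''\geq(1-1/p)(f')^2$. We impose no upper bound on $f$, and $ff''/(f')^2$ need not have a limit at infinity.

\subsection{Main results}
Our first theorem is a H\"older estimate with constants independent of the nonlinearity.

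\begin{theorem}\label{thm_int}
Let $2\leq k\leq n\leq2k+7$, and let $u\in C^4(B_1)$ be a stable solution of \eqref{eq} in $B_1\subset\R^n$, where $f\in C^2$ is positive and satisfies \eqref{conv}. Then
\begin{equation}\label{holder}
\norm{u}_{C^\alpha(\overline B_{1/2})}\leq C\left(\norm{u}_{L^1(B_1)}+\norm{\Delta u}_{L^{k+3}(B_1\setminus B_{3/4})}\right),
\end{equation}
where $\alpha>0$ and $C$ depend only on $n$ and $k$.
\end{theorem}

For the Dirichlet problem we assume that
\begin{equation}\label{hyp}
f\in C^\infty([0,\infty)),\quad f(0)>0,\quad f'>0,\quad f^{1/k}\text{ is convex},\quad \lim_{t\to\infty}\frac{f(t)}{t^k}=\infty,
\end{equation}
and that $\Omega$ is uniformly convex, meaning that all principal curvatures of $\partial\Omega$ are positive.

\begin{theorem}\label{thm_glob}
Let $2\leq k\leq n$, let $\Omega\subset\R^n$ be smooth, bounded, and uniformly convex, and let $f$ satisfy \eqref{hyp}. Let $u\in C^\infty(\overline\Omega)$ be a stable solution of \eqref{Dir} with $\lambda\geq\lambda_0>0$. Then
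\begin{equation}\label{energy}
\int_\Omega|u|\,S_k(D^2u)\,dx+\norm{D^2u}_{L^{2+\gamma}(\Omega)}\leq C
\end{equation}
for some $\gamma=\gamma(n,k)>0$. If moreover \eqref{dim} and \eqref{conv} hold, then
\begin{equation}\label{smooth}
\norm{u}_{C^m(\overline\Omega)}\leq C_m\qquad\text{for every }m\geq0.
\end{equation}
The constant $C$ depends only on $\Omega$, $k$, $f$, and $\lambda_0$, and $C_m$ depends in addition on $m$.
\end{theorem}

\subsection{Application: smoothness of the extremal solution}
The bound \eqref{smooth} allows us to follow the stable branch of \eqref{Dir} up to its endpoint.

\begin{theorem}\label{thm_ext}
Let $2\leq k\leq n\leq 2k+7$, let $\Omega\subset\R^n$ be smooth, bounded, and uniformly convex, and let $f$ satisfy \eqref{conv} and \eqref{hyp}. Then there is $\lambda^*\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] For $\lambda\in(0,\lambda^*)$, problem \eqref{Dir} has a largest solution $u_\lambda\in C^\infty(\overline\Omega)$. It is stable, and it is nonincreasing in $\lambda$.
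\item[(ii)] The extremal solution $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ belongs to $C^\infty(\overline\Omega)$ and solves \eqref{Dir} with $\lambda=\lambda^*$. The first eigenvalue of the linearized operator at $u^*$ is zero.
\item[(iii)] For $\lambda>\lambda^*$, problem \eqref{Dir} has no solution in $C^2(\overline\Omega)$.
\end{itemize}
\end{theorem}

The range of dimensions is optimal for every $k$. If $n\geq2k+8$, $\Omega=B_1$, and $f(t)=e^t$, then the radial solutions become unbounded as $\lambda$ tends to its extremal value \cite{JS}.

\subsection{Questions left open}
We have not been able to decide whether the convexity of $f^{1/k}$ is enough when $(k,n)\in\mathcal E$. We also do not know whether the last term in \eqref{holder} can be removed. Finally, we use the convexity of $\Omega$ to move planes, and it would be interesting to treat domains that are only uniformly $(k-1)$-convex.

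\subsection{Ingredients of the proofs}
As in \cite{CFRS} for the Laplacian and in \cite{CMS} for the $p$-Laplacian, we test \eqref{stab} with a derivative of $u$ times a weight, and we use the differentiated equation to remove $f$ from the inequality. In those papers the derivative is $x\cdot\nabla u$ and the weight is a power of $|x|$. Here the derivative is $h=\Delta u$, a positive subsolution of the linearized equation, and the weight is a power of $h$ itself. Thus
\[
\xi=h^\beta\zeta,
\]
with $\zeta$ a cut-off function. Schoen, Simon, and Yau \cite{SSY} used powers of the second fundamental form of a stable minimal hypersurface in this way. To reach dimension $n$ we need $4\beta>n-2k$.

The size of $\beta$ is governed by a pointwise lower bound for the third order terms in $Lh$. Such bounds are known as Jacobi inequalities. See Warren and Yuan \cite{WY} and Shankar and Yuan \cite{SY} for $k=2$, and Yan \cite{Y} for $k>n/2$. We prove the one we need in Lemma~\ref{lem_jacobi}. It holds in all of $\Gamma_k$, with the constant
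\begin{equation}\label{kappa}
\kappa=\frac{2kn}{n^2+k}.
\end{equation}
Its proof uses the recursive formula for quotients of symmetric functions employed by Huisken and Sinestrari \cite{HS}.

This inequality does not close the estimate by itself, because it contains an unfavorable multiple of $|\nabla S|^2/S$, where $S=S_k(D^2u)$. The second ingredient is to keep apart two integral inequalities. One holds for every admissible function, and the other expresses stability and the convexity of $f^{1/p}$. We add them with unequal weights, so that the terms containing $\Delta S$ do not cancel. For a suitable ratio of the weights, the integrand is a positive definite form in $(\nabla h,\nabla S)$.

\subsection{Plan of the paper}
Section~\ref{sec_key} contains the key estimate. We prove Theorem~\ref{thm_int} in Section~\ref{sec_int}, and Theorems~\ref{thm_glob} and~\ref{thm_ext} in Section~\ref{sec_glob}. The known estimates for Hessian equations that we use are stated in Appendix~\ref{app}.

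\section{The key estimate}\label{sec_key}

Given $p\geq k$, $\beta\geq1$, and $\theta>0$, we set $q=2\beta-1$ and
\begin{equation}\label{consts}
\begin{aligned}
a&=\beta^2-\theta q, &\qquad A&=a-\frac{k-1}{k}\,\frac{a^2}{\theta},\\
B&=a-\frac{(1-\theta)kq}{2}, & K&=k^2\Big(1-\frac1p\Big)-\theta k(k-1).
\end{aligned}
\end{equation}
We call $\beta$ a \emph{good exponent} for $(k,n,p)$ if there is $\theta>0$ such that
\begin{equation}\label{good}
0<a<\theta\kappa,\qquad K>0,\qquad AK>B^2.
\end{equation}
Good exponents will be found in Lemma~\ref{lem_exp}. The goal of this section is the following estimate.

\begin{lemma}\label{lem_key}
Let $u\in C^4(\Omega)$ be a stable solution of \eqref{eq}, where $f\in C^2$ is positive and $f^{1/p}$ is convex. Let $\beta$ be a good exponent for $(k,n,p)$, and let $h=\Delta u$. Then
\begin{equation}\label{key}
\int_\Omega|\nabla(h^\beta\zeta)|_T^2\,dx\leq C\int_\Omega h^{2\beta}|\nabla\zeta|_T^2\,dx\qquad\text{for all }\zeta\in C^1_c(\Omega),
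\end{equation}
where $C$ depends only on $n$, $k$, $p$, and $\beta$.
\end{lemma}

\begin{remark}\label{rmk}
We recall some standard facts; see \cite{CNS,W} and \cite[Section 2]{HS}. We write $(\mu|i)$ and $(\mu|ij)$ for the vector $\mu$ with the indicated entries removed. By convention $\sigma_0=1$, $\Gamma_0$ is the whole space, and $\sigma_j=0$ if $j$ exceeds the number of variables.
\begin{itemize}
\item[(a)] The cone $\Gamma_j$ is convex. If $\mu\in\Gamma_j$, then $(\mu|i)\in\Gamma_{j-1}$.
\item[(b)] The functions $\sigma_j^{1/j}$ (for $j\geq1$) and $\sigma_{j+1}/\sigma_j$ (for $j\geq0$) are concave in $\Gamma_j$.
\item[(c)] In $\Gamma_k$ we have $\sigma_k^{1/k}\leq C\sigma_{k-1}^{1/(k-1)}\leq C'\sigma_1$, and $|\mu|\leq\sigma_1$ since $k\geq2$.
\item[(d)] If $D^2u$ is diagonal with entries $\mu\in\Gamma_k$, then $T$ is diagonal with entries $T_i=\sigma_{k-1}(\mu|i)$, and
\[
\tr T=(n-k+1)\sigma_{k-1},\qquad \sum_iT_i\mu_i^2\geq\frac kn\sigma_1\sigma_k,\qquad T_i\leq\frac kn\tr T.
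\]
\end{itemize}
The last inequality holds because $\sigma_k$ is nondecreasing in the direction $(1,\dots,1)-\frac nk e_i$, which belongs to $\overline\Gamma_k$.
\end{remark}

We begin with two algebraic lemmas. In both, a vector $t$ is fixed, and dots denote directional derivatives along $t$.

\begin{lemma}\label{lem_quot}
For $\nu\in\Gamma_{k-1}\subset\R^{n-1}$, let
\[
R=\frac{\sigma_k(\nu)}{\sigma_{k-1}(\nu)},\qquad z=\sigma_1(\nu)-R,\qquad w_i=\frac{\sigma_{k-1}(\nu)}{\sigma_{k-2}(\nu|i)}.
\]
Then $z>0$ and, for every $t\in\R^{n-1}$,
\[
2\sum_i\frac{t_i^2}{w_i}-\ddot R\geq\kappa\,\frac{\dot z^2}{z}.
\]
\end{lemma}

\begin{proof}
By Remark~\ref{rmk}, the functions $w_i=\nu_i+\sigma_{k-1}(\nu|i)/\sigma_{k-2}(\nu|i)$ are positive and concave. Their sum is concave and symmetric, so it does not decrease when all entries of $\nu$ are replaced by their mean. Hence
\begin{equation}\label{sumw}
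\sum_iw_i\leq\frac{n-1}{k-1}\,\sigma_1.
\end{equation}
Let $W=\sum_i\nu_i^2/w_i$. The identity $\sum_i\sigma_{k-2}(\nu|i)\nu_i^2=\sigma_1\sigma_{k-1}-k\sigma_k$ gives
\begin{equation}\label{RW}
kR=\sigma_1-W\qquad\text{and}\qquad kz=(k-1)\sigma_1+W>0.
\end{equation}
From $\sigma_1^2\leq W\sum_iw_i$ and \eqref{sumw} we also get
\begin{equation}\label{Wlow}
(k-1)\sigma_1\leq(n-1)W.
\end{equation}

Set $r_i=t_i-\nu_i\dot w_i/w_i$. Differentiating $W$ and using $\ddot w_i\leq0$, we find
\[
\dot W=\sum_i\frac{\nu_i(t_i+r_i)}{w_i},\qquad
\ddot W=\sum_i\Big(\frac{2r_i^2}{w_i}-\frac{\nu_i^2\ddot w_i}{w_i^2}\Big)\geq2\sum_i\frac{r_i^2}{w_i}.
\]
Therefore, by \eqref{RW},
\[
2\sum_i\frac{t_i^2}{w_i}-\ddot R\geq2E,\qquad\text{where }E=\sum_i\frac{t_i^2+r_i^2/k}{w_i},
\]
and
\[
k\dot z=\sum_i\frac{((k-1)w_i+\nu_i)\,t_i+\nu_ir_i}{w_i}.
\]
The Cauchy--Schwarz inequality gives $k^2\dot z^2\leq DE$ with
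\begin{align*}
D&=\sum_i\frac{((k-1)w_i+\nu_i)^2+k\nu_i^2}{w_i}\leq(n+1)(k-1)\sigma_1+(k+1)W\\
&=\Big(n+\frac kn\Big)kz-\frac{n-k}{n}\big\{(n-1)W-(k-1)\sigma_1\big\}\leq\Big(n+\frac kn\Big)kz.
\end{align*}
Here we used \eqref{sumw}, \eqref{RW}, and \eqref{Wlow}, in this order. Thus $2E\geq\kappa\dot z^2/z$.
\end{proof}

The next lemma is our Jacobi inequality.

\begin{lemma}\label{lem_jacobi}
Let $\mu\in\Gamma_k\subset\R^n$, $t\in\R^n$, and $l\in\{1,\dots,n\}$. Write $S=\sigma_k(\mu)$, $h=\sigma_1(\mu)$, $T_l=\sigma_{k-1}(\mu|l)$, and
\[
X=\frac{\dot h}{h},\qquad Y=\frac{\dot S}{kS},\qquad Q=-\ddot S+2\sum_{i\neq l}\sigma_{k-2}(\mu|il)\,t_i^2.
\]
Then $S<T_lh$ and, for every $\eta\in\R$,
\begin{equation}\label{jacobi}
\begin{split}
Q\geq{}&(T_lh-S)\Big(2\eta-\frac{\eta^2}{\kappa}\Big)X^2\\
&+S\Big\{\Big(2\eta-\frac{k-1}{k}\eta^2\Big)X^2-2\eta XY-k(k-1)Y^2\Big\}.
\end{split}
\end{equation}
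\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem_quot} with $\nu=(\mu|l)$, and we set $y=\mu_l+R$. Then $S=T_ly$ and $h=y+z$. In particular $y>0$ and $T_lh-S=T_lz>0$.

Let $\tau=\dot T_l/T_l$ and $v=\dot y/y$, so that $kY=\tau+v$. Since $T_l^{1/(k-1)}$ is concave, we have $\ddot T_l\leq\frac{k-2}{k-1}T_l\tau^2$, and hence
\[
\ddot S=\ddot T_l\,y+2\dot T_l\,\dot y+T_l\ddot R\leq S\Big(\frac{k-2}{k-1}\tau^2+2\tau v\Big)+T_l\ddot R.
\]
Moreover,
\[
k(k-1)Y^2-\frac{k-2}{k-1}\tau^2-2\tau v=\frac{(\tau-(k-1)v)^2}{k(k-1)}=\frac{k}{k-1}(v-Y)^2.
\]
As $\sigma_{k-2}(\mu|il)=T_l/w_i$, Lemma~\ref{lem_quot} now yields
\[
Q+k(k-1)SY^2\geq\frac{k}{k-1}S(v-Y)^2+\kappa\,T_lz\Big(\frac{\dot z}{z}\Big)^2.
\]
To both terms on the right we apply the inequality $bs^2\geq2\eta Xs-\eta^2X^2/b$, valid for $b>0$ and $s\in\R$. Since $Sv+T_l\dot z=T_lhX$, this gives \eqref{jacobi}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_key}]
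Let $S=f(-u)$, $V=f'(-u)$, and let $\theta$ be as in \eqref{good}.

\medskip
\textbf{Step 1.} We derive two differential inequalities. At a given point, choose coordinates in which $D^2u$ is diagonal, with entries $\mu$. Applying $\Delta$ to $S=S_k(D^2u)$, we obtain
\[
Lh=\Delta S+\sum_l\sum_{i\neq j}\sigma_{k-2}(\mu|ij)\big(u_{ijl}^2-u_{iil}u_{jjl}\big).
\]
The coefficients $\sigma_{k-2}(\mu|ij)$ are positive, so we may discard the squares $u_{ijl}^2$ with three distinct indices. The remaining squares add up to $2\sum_l\sum_{i\neq l}\sigma_{k-2}(\mu|il)u_{iil}^2$. Thus
\begin{equation}\label{Lh}
Lh\geq\Delta S+\sum_lQ_l,
\end{equation}
where $Q_l$ is the quantity $Q$ of Lemma~\ref{lem_jacobi} for the index $l$ and the vector $t_i=u_{iil}$. The corresponding values of $X$ and $Y$ are $X_l=\partial_lh/h$ and $Y_l=\partial_lS/(kS)$.

On the other hand, $\Delta S=f''(-u)|\nabla u|^2-Vh$. By the convexity of $f^{1/p}$,
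\begin{equation}\label{Vh}
Vh\geq\Big(1-\frac1p\Big)\frac{|\nabla S|^2}{S}-\Delta S.
\end{equation}

\medskip
\textbf{Step 2.} Let $\xi=h^\beta\zeta$ and $\phi=h^q\zeta^2$, so that $\xi^2=h\phi$. We multiply \eqref{Lh} by $\phi$ and integrate by parts:
\begin{equation}\label{I1}
\int_\Omega\Big\{\phi\sum_lQ_l+T\nabla h\cdot\nabla\phi-\nabla S\cdot\nabla\phi\Big\}dx\leq0.
\end{equation}
We do the same with \eqref{Vh}, and then use the stability inequality \eqref{stab}:
\begin{equation}\label{I2}
\int_\Omega\Big\{\Big(1-\frac1p\Big)\phi\frac{|\nabla S|^2}{S}+\nabla S\cdot\nabla\phi-|\nabla\xi|_T^2\Big\}dx\leq0.
\end{equation}
Adding $\theta$ times \eqref{I1} to \eqref{I2}, and moving the terms with $\nabla\zeta$ to the right, we get
\begin{equation}\label{I3}
\begin{split}
\int_\Omega\phi\sum_lP_l\,dx\leq{}&\int_\Omega h^{2\beta}|\nabla\zeta|_T^2\,dx\\
&+2\int_\Omega h^q\zeta\,\big\{(\beta-\theta)T\nabla h+(\theta-1)\nabla S\big\}\cdot\nabla\zeta\,dx,
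\end{split}
\end{equation}
where, with $a$ as in \eqref{consts},
\[
P_l=\theta Q_l-a\,T_lhX_l^2+(1-\theta)kq\,SX_lY_l+k^2\Big(1-\frac1p\Big)SY_l^2.
\]

\medskip
\textbf{Step 3.} We apply \eqref{jacobi} with $\eta=a/\theta$ and find
\[
P_l\geq(T_lh-S)\,a\Big(1-\frac{a}{\theta\kappa}\Big)X_l^2+S\big(AX_l^2-2BX_lY_l+KY_l^2\big).
\]
By \eqref{good}, there is $c>0$ such that $P_l\geq c\,(T_lhX_l^2+k^2SY_l^2)$. Hence
\[
\sum_lP_l\geq c\,G,\qquad\text{where }G=\frac{|\nabla h|_T^2}{h}+\frac{|\nabla S|^2}{S}.
\]
Since $S<T_lh$ for every $l$, we have $S|\nabla\zeta|^2\leq h|\nabla\zeta|_T^2$. The last integrand in \eqref{I3} is therefore at most $C(\phi G)^{1/2}h^\beta|\nabla\zeta|_T$. By Young's inequality,
\[
\int_\Omega\phi\,G\,dx\leq C\int_\Omega h^{2\beta}|\nabla\zeta|_T^2\,dx.
\]
As $\phi G\geq h^{2\beta-2}|\nabla h|_T^2\zeta^2$, this proves \eqref{key}.
\end{proof}

It remains to find good exponents.

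\begin{lemma}\label{lem_exp}
For all $2\leq k\leq n$ there is a good exponent $\beta>1$ for $(k,n,k)$. If $n\leq2k+7$ and $p$ is given by \eqref{conv}, then there is a good exponent $\beta\in(1,2)$ for $(k,n,p)$ such that
\begin{equation}\label{beta}
4\beta>n-2k.
\end{equation}
\end{lemma}

\begin{proof}
The conditions \eqref{good} are open, so a good exponent can always be increased slightly.

For the first statement, take $p=k$, $\beta=1$, and $\theta=1-\e$. Then $a=\e$, $A=\e+O(\e^2)$, $B=(1-k/2)\e$, and $K=k(k-1)\e$. Since $k(k-1)>(k/2-1)^2$, conditions \eqref{good} hold for small $\e>0$.

For the second statement, note that $n$ enters \eqref{good} only through $\kappa$, which decreases with $n$. It is thus enough to show that $\beta=(n-2k)/4$ is good for the largest $n$ associated with each pair $(k,p)$.

\smallskip
\emph{Case 1: $k\geq8$.} Here $n=2k+7$, $p=k$, and $\beta=7/4$. We take $\theta=1-\e$ with $\e=\frac{4}{3k(k-1)}\leq\frac1{42}$. Then
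\[
a=\frac9{16}+\frac52\e<0.63,\qquad K=\frac43,\qquad B=\frac9{16}-\frac54(k-2)\e\in\Big(0,\frac9{16}\Big).
\]
Since $2/\kappa=2+7/k+1/n<3$, we have $\theta\kappa>0.65>a$. The inequality $\frac{k-1}{k}\frac a\theta\leq\frac9{16}$ is equivalent to $\frac{10}{3k}+\frac{3}{4(k-1)}\leq\frac9{16}$, which is true for $k\geq8$. Therefore $A\geq\frac9{16}\cdot\frac7{16}$, and $AK\geq\frac{84}{256}>\frac{81}{256}>B^2$.

\smallskip
\emph{Case 2: $k\leq7$.} We choose $\theta$ as in the table below. The values of $\theta$ and $a$ are exact. The last four columns are bounds obtained by substitution in \eqref{kappa} and \eqref{consts}.
\[
\begin{array}{cccc|cc|cccc}
k&n&p&\beta&\theta&a&\theta\kappa\geq&A\geq&K\geq&|B|\leq\\ \hline
2&9&2&5/4&0.9&0.2125&0.39&0.18&0.20&0.07\\
3,4,5,6&2k+6&k&3/2&0.92&0.41&0.45&0.22&0.48&0.17\\
2&11&7&7/4&1.085&0.35&0.38&0.29&1.25&0.57\\
3&13&7&7/4&1.045&0.45&0.47&0.32&1.44&0.62\\
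4&15&7&7/4&1.025&0.5&0.53&0.31&1.41&0.63\\
5&17&7&7/4&1&0.5625&0.57&0.30&1.42&0.57\\
6&19&7&7/4&0.985&0.6&0.61&0.29&1.30&0.49\\
7&21&7&7/4&0.975&0.625&0.63&0.28&1.05&0.41
\end{array}
\]
Every row satisfies \eqref{good}.
\end{proof}

\section{The H\"older estimate}\label{sec_int}

We now combine Lemma~\ref{lem_key} with a Hardy inequality for $L$. This gives a Morrey bound for $S_k(D^2u)$, and potential theory does the rest.

\begin{proof}[Proof of Theorem~\ref{thm_int}]
If $n<2k$, the estimate holds for all admissible functions by Theorem~\ref{thm_pot}(i). Assume then that $n\geq2k$, and let $N$ be the sum of the two norms on the right of \eqref{holder}. Take $\beta\in(1,2)$ as in \eqref{beta} and set $P=k-1+2\beta\in(k,k+3)$. Since $2P>n-2$, we can fix $s\in(0,2)$ such that
\[
\delta:=2-\frac{n-s}{P}>0.
\]

\medskip
\textbf{Step 1.} We claim that $S=S_k(D^2u)$ satisfies
\begin{equation}\label{morrey}
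\Big(\rho^{2k-n}\int_{B_\rho(x_0)}S\,dx\Big)^{1/k}\leq CN\rho^\delta\qquad\text{whenever }B_\rho(x_0)\subset B_{3/4}.
\end{equation}
Let $r=|x-x_0|$ and $e=(x-x_0)/r$. By Remark~\ref{rmk}(d), $Te\cdot e\leq\frac12\tr T$. Since $T$ is divergence free,
\[
\diver\big(r^{1-s}Te\big)=r^{-s}(\tr T-s\,Te\cdot e)\geq\Big(1-\frac s2\Big)r^{-s}\tr T.
\]
We multiply by $\xi^2$, with $\xi\in C^1_c(B_1)$, integrate by parts, and apply the Cauchy--Schwarz inequality. As $r^{2-s}$ is bounded, we obtain
\[
\int_{B_1}\xi^2r^{-s}\tr T\,dx\leq C\int_{B_1}|\nabla\xi|_T^2\,dx.
\]
Now take $\xi=h^\beta\zeta$, where $\zeta$ is a cut-off function equal to $1$ in $B_{3/4}$. By Remark~\ref{rmk}, $cS^{P/k}\leq h^{2\beta}\tr T\leq Ch^P$. Hence Lemma~\ref{lem_key} gives
\[
\int_{B_{3/4}}S^{P/k}r^{-s}\,dx\leq C\int_{B_1\setminus B_{3/4}}h^P\,dx\leq CN^P,
\]
and \eqref{morrey} follows from H\"older's inequality.

\medskip
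\textbf{Step 2.} Fix $x_0\in\overline B_{1/2}$, and let $M(\rho)$ and $m(\rho)$ be the supremum and the infimum of $u$ in $B_\rho(x_0)$. For $\rho\leq1/28$, we apply Theorem~\ref{thm_pot}(ii) to $u-M(7\rho)$, at each point of $B_\rho(x_0)$ and with $R=2\rho$. In view of \eqref{morrey}, this gives
\begin{equation}\label{harnack}
M(7\rho)-m(\rho)\leq C_0\big\{M(7\rho)-M(\rho)+N\rho^\delta\big\}
\end{equation}
with $C_0>1$. Since $u$ is subharmonic, $M(1/4)\leq CN$. Clearly $M(1/28)\geq-CN$. Thus \eqref{harnack} shows that $|u|\leq CN$ in $B_{1/28}(x_0)$. It also shows that $\omega=M-m$ satisfies
\[
\omega(\rho)\leq\Big(1-\frac1{C_0}\Big)\omega(7\rho)+N\rho^\delta.
\]
Iterating, we get $\omega(\rho)\leq CN\rho^\alpha$ for some $\alpha>0$, which proves \eqref{holder}.
\end{proof}

\section{Global estimates in convex domains. The extremal solution}\label{sec_glob}

Throughout this section $\Omega$ is smooth, bounded, and uniformly convex, and $f$ satisfies \eqref{hyp}. Positive constants $c$ and $C$ depend only on $\Omega$, $k$, $f$, and $\lambda_0$. We write
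\[
S=\lambda f(-u),\qquad V=\lambda f'(-u),\qquad h=\Delta u,\qquad d=\dist(\cdot,\partial\Omega).
\]
If $\lambda\geq\lambda_0$, then $S\geq c$, $V\geq c$, and, by Remark~\ref{rmk}, $h\geq c$ and $\tr T\geq c$.

We first bound the Hessian on the boundary. Stability is not needed for this. The proof combines the arguments of de Figueiredo, Lions, and Nussbaum \cite{FLN} and of Caffarelli, Nirenberg, and Spruck \cite{CNS}. We include it because the constants must not depend on $\norm{u}_{L^\infty(\Omega)}$.

\begin{lemma}\label{lem_bdry}
Let $u\in C^\infty(\overline\Omega)$ solve \eqref{Dir} with $\lambda\geq\lambda_0$. Then $\lambda\leq C$, and there is $\delta=\delta(\Omega)>0$ such that
\[
|u|+|\nabla u|\leq C\quad\text{in }\{d\leq\delta\}\qquad\text{and}\qquad|D^2u|\leq C\quad\text{on }\partial\Omega.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\varphi>0$ be a first Dirichlet eigenfunction of the Laplacian in $\Omega$. Since $\Delta u\geq cS^{1/k}$,
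\[
\lambda^{1/k}\int_\Omega f(|u|)^{1/k}\varphi\,dx\leq C\int_\Omega|u|\varphi\,dx.
\]
As $f^{1/k}$ is positive and superlinear, it follows that $\lambda\leq C$ and $\int_\Omega|u|\varphi\,dx\leq C$.

The equation is invariant under reflections, and the set of admissible matrices is convex. Hence the difference between $u$ and a reflection of $u$ solves a linear uniformly elliptic equation with bounded coefficients, and the method of moving planes applies \cite{BN}. As in \cite{FLN}, the uniform convexity of $\Omega$ then provides $\delta>0$ and $c_0>0$, depending only on $\Omega$, with the following property. For each $x$ with $d(x)\leq2\delta$, there is a subset of $\Omega$ of measure at least $c_0$ on which $|u|\geq|u(x)|$. Together with the integral bound, this gives $|u|\leq C$ in $\{d\leq2\delta\}$.

\medskip
\textbf{Step 2.} Take a boundary point as the origin, with inner normal $e_n$. There is $R=R(\Omega)$ such that $|x|^2\leq2Rx_n$ in $\Omega$. Thus
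\[
\psi:=4Rx_n-|x|^2\geq|x|^2\qquad\text{in }\overline\Omega.
\]
For a large constant $N$, the convex function $-N\psi$ satisfies $S_k(D^2(-N\psi))\geq S$ in $\Omega\cap B_{2\delta}$, and it lies below $u$ on the boundary of this set. By comparison, $u\geq-N\psi$ there. Therefore $|u|\leq Cd$ in $\{d\leq2\delta\}$.

If $\rho=d(x)\in(0,\delta]$, the function $v(y)=u(x+\rho y)/\rho$ is bounded by $C$ in $B_1$ and solves $S_k(D^2v)=\rho^k\lambda f(-\rho v)$. Theorem~\ref{thm_CW}(i) then gives $|\nabla u(x)|\leq C$. We also have $|\nabla u|\geq c$ on $\partial\Omega$, because $\Delta u\geq c$ in $\Omega$.

\medskip
\textbf{Step 3.} After a rotation, $\partial\Omega$ is given near the origin by $x_n=\frac12\sum_{i<n}b_ix_i^2+O(|x|^3)$, with $c\leq b_i\leq C$. Then $u_{ij}(0)=|\nabla u(0)|\,b_i\delta_{ij}$ for $i,j<n$.

For $i<n$, the vector field $Z=(1-b_ix_n)\partial_i+b_ix_i\partial_n$ generates rigid motions, so $L(Zu)=ZS$. Hence $|Zu|+|L(Zu)|\leq C$ in $\Omega\cap B_\delta$. In addition $|Zu|\leq C|x|^2$ on $\partial\Omega\cap B_\delta$. Since $L\psi=-2\tr T\leq-c$, the maximum principle gives $|Zu|\leq C\psi$ in $\Omega\cap B_\delta$. Therefore $|u_{in}(0)|\leq C$.

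Finally, $S(0)$ equals $|\nabla u(0)|^{k-1}\sigma_{k-1}(b)\,u_{nn}(0)$ plus a polynomial in the second derivatives already estimated. Thus $|u_{nn}(0)|\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_glob}]
\textbf{Step 1.} Let $p\geq k$ be such that $f^{1/p}$ is convex, and let $\beta$ be a good exponent for $(k,n,p)$. We claim that
\begin{equation}\label{Vint}
\int_\Omega Vh^{2\beta}\,dx\leq C.
\end{equation}
First, \eqref{Lh}, \eqref{jacobi} with $\eta=0$, and \eqref{Vh} give
\begin{equation}\label{sub}
Lh\geq\Delta S-\frac{k-1}{k}\frac{|\nabla S|^2}{S}\geq-Vh.
\end{equation}
By Lemma~\ref{lem_bdry}, $h<M$ on $\partial\Omega$ for a controlled constant $M$. Let $\chi$ be a smooth nondecreasing function with $\chi=0$ in $(-\infty,M]$ and $\chi=1$ in $[2M,\infty)$. Then $\zeta=\chi(h)$ has compact support in $\Omega$, and $h^{2\beta}\chi'(h)^2\leq C\chi'(h)$. Using stability, Lemma~\ref{lem_key}, and \eqref{sub}, we obtain
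\begin{align*}
\int_{\{h\geq2M\}}Vh^{2\beta}\,dx&\leq\int_\Omega|\nabla(h^\beta\zeta)|_T^2\,dx\leq C_1\int_\Omega\chi'(h)|\nabla h|_T^2\,dx\\
&=-C_1\int_\Omega\zeta\,Lh\,dx\leq C_1\int_\Omega Vh\,dx.
\end{align*}
Choose $M'\geq2M$ with $(M')^{2\beta-1}\geq2C_1$. The part of the last integral over $\{h>M'\}$ is absorbed by the left-hand side. In $\{h\leq M'\}$ we have $S\leq Ch^k\leq C$, hence $|u|\leq C$, and hence $V\leq C$. This proves \eqref{Vint}.

\medskip
\textbf{Step 2.} Since $f$ is convex and $f'(0)>0$, we have $f(t)\leq f(0)+tf'(t)\leq C(1+t)f'(t)$. As $h\geq cS^{1/k}$, the bound \eqref{Vint} implies
\begin{equation}\label{Sint}
\int_\Omega\frac{S^{1+2\beta/k}}{1+|u|}\,dx\leq C.
\end{equation}
Take $p=k$ and the exponent $\beta>1$ given by the first part of Lemma~\ref{lem_exp}. Since $S^{1/k}\geq c(1+|u|)$, inequality \eqref{Sint} bounds $\int_\Omega|u|S\,dx$. Since $V\geq c$ and $|D^2u|\leq h$, inequality \eqref{Vint} bounds $D^2u$ in $L^{2\beta}(\Omega)$. This proves \eqref{energy}.

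\medskip
\textbf{Step 3.} Assume now \eqref{dim} and \eqref{conv}, and take $\beta$ as in \eqref{beta}. Then $r=1+2\beta/k$ is larger than $n/(2k)$. By Theorem~\ref{thm_CW}(ii) and \eqref{Sint},
\[
\norm{u}_{L^\infty(\Omega)}^{k+2\beta}\leq C\int_\Omega S^r\,dx\leq C\big(1+\norm{u}_{L^\infty(\Omega)}\big).
\]
Thus $|u|\leq C$ in $\Omega$. By Theorem~\ref{thm_CW}(i) and Lemma~\ref{lem_bdry}, also $|\nabla u|\leq C$ in $\Omega$.

Inequality \eqref{sub} now reads $Lh\geq-Ch$. By Remark~\ref{rmk}(d),
\[
\tfrac12L|\nabla u|^2=\sum_iT_i\mu_i^2-V|\nabla u|^2\geq ch-C.
\]
Hence $L(h+N|\nabla u|^2)\geq h-C$ for a large constant $N$. Looking at a maximum point of $h+N|\nabla u|^2$ and using Lemma~\ref{lem_bdry}, we conclude that $|D^2u|\leq h\leq C$ in $\overline\Omega$.

Since $S\geq c$, the concave equation $S_k(D^2u)^{1/k}=(\lambda f(-u))^{1/k}$ is uniformly elliptic, with controlled constants. The Evans--Krylov and Schauder estimates up to the boundary \cite[Chapters 6 and 17]{GT} yield \eqref{smooth}.
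\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ext}]
For a smooth solution $u$ of \eqref{Dir}, let $\Lambda(u)$ be the first Dirichlet eigenvalue of $-L-V$. Thus $u$ is stable exactly when $\Lambda(u)\geq0$.

Let $v\in C^2(\overline\Omega)$ be a solution with parameter $\lambda'\geq\lambda$. The concavity and homogeneity of $S_k^{1/k}$, followed by the convexity of $f^{1/k}$, give
\[
Lv\geq kS^{1-1/k}\big(\lambda'f(-v)\big)^{1/k}\geq kS+V(u-v).
\]
Since $Lu=kS$, we get $(L+V)(v-u)\geq0$, and the inequality is strict if $\lambda'>\lambda$. If $\Lambda(u)>0$, we apply the maximum principle. If $\Lambda(u)=0$, we integrate against the first eigenfunction. In this way,
\begin{equation}\label{comp}
\Lambda(u)>0\ \Longrightarrow\ v\leq u,\qquad\qquad\Lambda(u)=0\ \Longrightarrow\ \lambda'=\lambda.
\end{equation}

Let $J$ be the set of $\lambda>0$ for which \eqref{Dir} has a smooth solution with $\Lambda>0$. By \eqref{comp}, this solution $u_\lambda$ is unique, is the largest solution, and is nonincreasing in $\lambda$. The set $J$ is open by the implicit function theorem in $C^{2,\alpha}(\overline\Omega)$ and Schauder theory. It is bounded by Lemma~\ref{lem_bdry}.

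The set $J$ also contains all small $\lambda$. To see this, extend $f$ smoothly to $\R$ and write $u=\tau w$ with $\tau=\lambda^{1/k}$. The equation becomes $S_k(D^2w)=f(-\tau w)$. For $\tau=0$ it has a smooth admissible solution vanishing on $\partial\Omega$ \cite{CNS}. At this solution the linearized operator has no zeroth order term, so its first eigenvalue is positive and the implicit function theorem applies.

Let $(0,\lambda^*)$ be the corresponding component of $J$. By Theorem~\ref{thm_glob} and monotonicity, $u_\lambda$ converges in $C^\infty(\overline\Omega)$ to a function $u^*$ as $\lambda\uparrow\lambda^*$. The limit solves \eqref{Dir} with $\lambda=\lambda^*$, and it is admissible because $S_k(D^2u^*)>0$. We have $\Lambda(u^*)\geq0$, and in fact $\Lambda(u^*)=0$ since $\lambda^*\notin J$. This proves (i) and (ii). Statement (iii) follows from \eqref{comp}.
\end{proof}

\appendix
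\section{Known estimates for Hessian equations}\label{app}

The first part of the next theorem is due to Trudinger and Wang \cite{TW}, and the second to Labutin \cite{L}.

\begin{theorem}\label{thm_pot}
Let $u\in C^2$ be admissible. The following hold with $C=C(n,k)$.
\begin{itemize}
\item[(i)] If $n<2k$, then $\norm{u}_{C^{0,2-n/k}(\overline B_{1/2})}\leq C\norm{u}_{L^1(B_1)}$.
\item[(ii)] If $n\geq2k$ and $u\leq0$ in $B_{3R}(x)$, then
\[
|u(x)|\leq C\inf_{B_R(x)}|u|+C\int_0^{2R}\Big(\rho^{2k-n}\int_{B_\rho(x)}S_k(D^2u)\,dy\Big)^{1/k}\frac{d\rho}{\rho}.
\]
\end{itemize}
\end{theorem}

The following two estimates can be found in Chou and Wang \cite{CW}; see also \cite[Sections 4 and 5]{W}.

\begin{theorem}\label{thm_CW}
Let $u$ be smooth and admissible.
\begin{itemize}
\item[(i)] If $S_k(D^2u)=g(u)>0$ and $|u|\leq M$ in $B_1$, then $|\nabla u(0)|$ is bounded in terms of $n$, $k$, $M$, and $\norm{g^{1/k}}_{C^{0,1}}$, the norm being taken over the range of $u$.
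\item[(ii)] If $\Omega$ is smooth, bounded, and uniformly convex, $u=0$ on $\partial\Omega$, and $r>\max\{1,n/(2k)\}$, then
\[
\norm{u}_{L^\infty(\Omega)}\leq C(\Omega,k,r)\,\norm{S_k(D^2u)}_{L^r(\Omega)}^{1/k}.
\]
\end{itemize}
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BN} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. \textbf{22} (1991), 1--37.

\bibitem{B} H. Brezis, \emph{Is there failure of the inverse function theorem?}, in: Morse theory, minimax theory and their applications to nonlinear differential equations, Int. Press, 2003, 23--33.

\bibitem{BV} H. Brezis and J. L. V\'azquez, \emph{Blow-up solutions of some nonlinear elliptic problems}, Rev. Mat. Univ. Complut. Madrid \textbf{10} (1997), 443--469.

\bibitem{C} X. Cabr\'e, \emph{Regularity of minimizers of semilinear elliptic problems up to dimension 4}, Comm. Pure Appl. Math. \textbf{63} (2010), 1362--1380.

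\bibitem{C2} X. Cabr\'e, \emph{Stable solutions to reaction-diffusion elliptic problems}, arXiv:2603.03161.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, and J. Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. \textbf{224} (2020), 187--252.

\bibitem{CMS} X. Cabr\'e, P. Miraglio, and M. Sanch\'on, \emph{Optimal regularity of stable solutions to nonlinear equations involving the $p$-Laplacian}, Adv. Calc. Var. \textbf{15} (2022), 749--785.

\bibitem{CNS} L. Caffarelli, L. Nirenberg, and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III: Functions of the eigenvalues of the Hessian}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Ration. Mech. Anal. \textbf{58} (1975), 207--218.

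\bibitem{FLN} D. G. de Figueiredo, P.-L. Lions, and R. D. Nussbaum, \emph{A priori estimates and existence of positive solutions of semilinear elliptic equations}, J. Math. Pures Appl. \textbf{61} (1982), 41--63.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. \textbf{183} (1999), 45--70.

\bibitem{J} J. Jacobsen, \emph{Global bifurcation problems associated with $k$-Hessian operators}, Topol. Methods Nonlinear Anal. \textbf{14} (1999), 81--130.

\bibitem{JS} J. Jacobsen and K. Schmitt, \emph{The Liouville--Bratu--Gelfand problem for radial operators}, J. Differential Equations \textbf{184} (2002), 283--298.

\bibitem{L} D. A. Labutin, \emph{Potential estimates for a class of fully nonlinear elliptic equations}, Duke Math. J. \textbf{111} (2002), 1--49.

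\bibitem{NS} M. A. Navarro and J. S\'anchez, \emph{Sharp estimates of semistable radial solutions of $k$-Hessian equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{150} (2020), 2083--2115.

\bibitem{N} G. Nedev, \emph{Regularity of the extremal solution of semilinear elliptic equations}, C. R. Acad. Sci. Paris \textbf{330} (2000), 997--1002.

\bibitem{SV} J. S\'anchez and V. Vergara, \emph{Bounded solutions of a $k$-Hessian equation in a ball}, J. Differential Equations \textbf{261} (2016), 797--820.

\bibitem{SSY} R. Schoen, L. Simon, and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. \textbf{134} (1975), 275--288.

\bibitem{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. \textbf{201} (2025), 489--513.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, \emph{Hessian measures II}, Ann. of Math. \textbf{150} (1999), 579--604.

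\bibitem{W} X.-J. Wang, \emph{The $k$-Hessian equation}, in: Geometric analysis and PDEs, Lecture Notes in Math. 1977, Springer, 2009, 177--252.

\bibitem{WY} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. \textbf{62} (2009), 305--321.

\bibitem{Y} J. Yan, \emph{Global curvature estimates for $\sigma_k$ curvature equations with $k\geq n/2$}, arXiv:2608.25665.

\end{thebibliography}

\end{document}
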